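\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bw}{\mathbf w}
\newcommand{\bff}{\mathbf f}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}

\title{The exact proportion of critical zeros of a generic Epstein zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the proportion of zeros on the critical line for the Epstein zeta function of a generic real binary quadratic form. As the height grows it tends to $1/\sqrt3$, in measure on the space of forms. Almost all of these critical zeros are simple, and we find the limiting horizontal distribution of the other zeros. The proof is unconditional. It shows that Hardy's function converges to a Gaussian process, by means of a rigidity theorem for stationary solutions of the Helmholtz equation.
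\end{abstract}

\section{Introduction}

Every positive definite real binary quadratic form is a multiple of $Q_z(m,n)=|mz+n|^2/\Imag z$ for some $z$ in the upper half-plane $\mathbb H$. Its Epstein zeta function satisfies
\[
 \zeta(s,z)=\frac12\sum_{(m,n)\ne(0,0)}Q_z(m,n)^{-s},\qquad
 \zeta(s,z)=\chi(s)\zeta(1-s,z),\qquad
 \chi(s)=\pi^{2s-1}\frac{\Gamma(1-s)}{\Gamma(s)} .
\]
Write $N(T,z)$ for the number of its zeros $\beta+i\gamma$ with $0<\gamma\le T$, with multiplicity, and $N_0(T,z)$ for the number of these on the line $\beta=\frac12$. The argument principle gives, for each $z$,
\begin{equation}\label{eq:N}
 N(T,z)\sim\pi^{-1}T\log T .
\end{equation}

The methods of Selberg and Levinson, and the pair-correlation method, give lower bounds for proportions of critical zeros. Pearce-Crump \cite{PC} has recently optimised the first of these, with a view to zeta functions that the others do not reach. Generic Epstein zeta functions, which have no Euler product, are natural examples. For them we find the proportion itself.

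\begin{theorem}\label{thm:main}
Let $\mathbb P$ be an absolutely continuous probability measure on $\mathbb H$. For every $\varepsilon>0$,
\[
 \lim_{T\to\infty}\mathbb P\Bigl\{z:\ \Bigl|\frac{N_0(T,z)}{N(T,z)}-\frac1{\sqrt3}\Bigr|>\varepsilon\Bigr\}=0 .
\]
The same holds if only simple critical zeros are counted. For every $\alpha>0$, the proportion of zeros with $|\beta-\frac12|\le\alpha/\log T$ converges in the same sense to
\[
 \Phi(\alpha)=\frac12\,\frac{d}{d\alpha}\operatorname{arcosh}\frac{\sinh2\alpha}{2\alpha}.
\]
\end{theorem}

\begin{remark}
The convergence is in measure, and the proof gives no rate. We obtain convergence for almost every $z$ along a subsequence of heights, but not along all heights. Nothing is claimed for any particular form, or for the Riemann zeta function.
\end{remark}

\subsection{The method}

Like Selberg, we count sign changes of Hardy's function, here $Z(t,z)=\chi(\frac12+it)^{-1/2}\zeta(\frac12+it,z)$. Mean-value inequalities only bound their number, so we determine the whole local distribution of $Z$. Let $G$ be the real stationary Gaussian process with mean zero and covariance $\sin\tau/\tau$. It extends to a random entire function.

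\begin{theorem}\label{thm:gauss}
Choose $z$ according to $\mathbb P$ and, independently, $t$ uniformly in $[T,2T]$. As $T\to\infty$, the function
\[
 \tau\longmapsto\frac{Z(t+\tau/\log T,z)}{|\zeta(1+2it)|\sqrt{(6/\pi)\log T}}
\]
converges in law to $G$, in the topology of locally uniform convergence on $\mathbb C$.
\end{theorem}

We compute no moment beyond the fourth. Instead we use the fact that $Z$ is a Laplace eigenfunction in $z$. On the scale $1/t$ its limits are stationary solutions of $\Delta f+f=0$ in the plane, and these turn out to be rigid.

\begin{theorem}\label{thm:rigid}
Suppose that a real ergodic stationary random field on $\R^2$ has finite variance, and that its spectral measure lies on the unit circle and has bounded density with respect to arc length. Then the field is Gaussian.
\end{theorem}

\subsection{Summary of the paper}

Section~\ref{sec:history} describes earlier work. All the arithmetic is in Section~\ref{sec:mean}. Theorem~\ref{thm:rigid} is proved by contradiction in Sections~\ref{sec:waves}--\ref{sec:rigid}. We take a field that is as far from Gaussian as possible, and show that its symmetries form a Lie group. Inside this group we enlarge the translations to a suitable abelian group $A$. Two samples that nearly agree on a large ball in $A$ then go on agreeing, after a linear change of variable. There are consequently too few distinct samples, and a fourth-moment bound is violated. Section~\ref{sec:zeros} deduces Theorems~\ref{thm:gauss} and~\ref{thm:main}.

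\section{Historical context: Selberg, Bombieri--Hejhal and random waves}\label{sec:history}

\subsection{Critical zeros}

Selberg \cite{Sel} proved that a positive proportion of the zeros of $\zeta(s)$ are critical. Pair correlation now gives more than two thirds \cite{AF}. For Epstein zeta functions, Potter and Titchmarsh \cite{PT} and Kober \cite{Ko} found infinitely many critical zeros. When the form is rational, $\zeta(s,z)$ is a finite combination of Euler products. In that case Rezvyakova \cite{Re} obtained a positive proportion by Selberg's method, and Bombieri and Hejhal \cite{BH} obtained proportion one from the generalised Riemann hypothesis and a spacing hypothesis. Lamzouri \cite{La} has used their approach unconditionally to reach $31\%$ for combinations of two Dirichlet $L$-functions. Theorem~\ref{thm:main} shows that the behaviour expected of rational forms is not typical.

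\subsection{Random polynomials and random waves}

The constant $1/\sqrt3$ is the proportion of real zeros of a random trigonometric polynomial; see Dunnage \cite{Du} and Bogomolny, Bohigas and Leboeuf \cite{BBL}, and Feldheim \cite{Fe} for the non-real zeros of $G$. Farmer, Mezzadri and Snaith \cite{FMS} discuss such polynomials as a model for Dirichlet series with a functional equation and no Euler product, with generic Epstein zeta functions as the example. Our results confirm that model.

Since $\zeta(s,z)/\zeta(2s)$ is an Eisenstein series, Theorem~\ref{thm:gauss} is also related to the random wave conjecture \cite{Be,HR}. The regularised fourth moment in that conjecture was evaluated by Djankovi\'c and Khan \cite{DK}.

\subsection{Rigidity}

Foia\c s and Str\u atil\u a \cite{FS} showed that an ergodic process with atomless spectrum on a Kronecker set is Gaussian. The circle is not such a set. Curvature alone does not explain Theorem~\ref{thm:rigid} either, since theta sums, whose frequencies lie on a parabola, have non-Gaussian limits \cite{Ma}. The relevant property of the circle is isolated in Lemma~\ref{lem:rotation}.

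The proof borrows several ideas: the $L^4$ orthogonality of Fefferman and C\'ordoba, Ratner's study of the first divergence of nearby orbits \cite{Ra}, velocity averaging \cite{GLPS}, and the blow-up arguments of elliptic regularity theory.

\section{Mean values of the truncated series}\label{sec:mean}

In this section $z$ and $t/T$ are independent, with fixed smooth densities of compact support in $\mathbb H$ and $(0,\infty)$. Put $\LL=\log T$. The letter $v$ runs over non-zero integer vectors modulo sign, and $Q(v)=Q_z(v)\asymp|v|^2$.

\begin{lemma}\label{lem:second}
If $t^j\partial_t^jc_v(z,t)\ll(1+|v|^2/T)^{-2}$ for $j\le2$, then
\[
 \E\Bigl|\sum_vc_vQ(v)^{-1/2-it}\Bigr|^2=\E\sum_v\frac{|c_v|^2}{Q(v)}+O(1).
\]
\end{lemma}

\begin{proof}
Integration by parts in $t$ attaches the factor $(1+T|\log(Q(v)/Q(v'))|)^{-2}$ to a pair $v\ne v'$. Pairs of incomparable length therefore contribute $O(1/T)$.

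Otherwise put $\rho=\min|v\pm v'|$. Then $(Q(v)-Q(v'))\Imag z=a|z|^2+b\Real z+c$, where $|(a,b,c)|\asymp\rho|v|$. A non-zero function of this shape never vanishes together with its gradient on $\mathbb H$. By compactness, $|Q(v)-Q(v')|\le\delta\rho|v|$ has probability $O(\delta)$, so the factor has mean $O(|v|/(T\rho))$. Summation over $v'$ leaves $O(T^{-1}\sum_v(1+|v|^2/T)^{-4})=O(1)$.
\end{proof}

For $v=(m,n)$ and $\vartheta=\arg(mz+n)$, put
\[
 n_v=(\Imag z)\nabla_z\log Q(v)=(\sin2\vartheta,-\cos2\vartheta).
\]
Fix $0<\eta<1$. For $h\in\R^2$ and $\tau\in\R$, define
\begin{align*}
 U_T(h,\tau)&=\LL^{-1/2}\sum_{\substack{v\ \mathrm{primitive}\\|v|^2\le T^{1-\eta}}}
 Q(v)^{-1/2-it-i\tau/\LL}e^{-ih\cdot n_v},\\
 \mathcal K(h,\tau)&=\frac3\pi J_0(|h|)\int_0^{1-\eta}e^{-i\tau a}\,da .
\end{align*}

\begin{proposition}\label{prop:moments}
Let $U_j=U_T(h_j,\tau_j)$ and $\mathcal K_{jk}=\mathcal K(h_j-h_k,\tau_j-\tau_k)$. As $T\to\infty$, locally uniformly in the parameters,
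\[
 \E\,U_1\overline{U_2}\to\mathcal K_{12},\qquad
 \E\,U_1U_2\overline{U_3U_4}\to\mathcal K_{13}\mathcal K_{24}+\mathcal K_{14}\mathcal K_{23}.
\]
\end{proposition}

\begin{proof}
Primitive lattice points are equidistributed in sectors, so the diagonal terms give the stated limits. Lemma~\ref{lem:second} and polarisation settle the second moment.

For the fourth moment take $\{v_1,v_2\}\ne\{v_3,v_4\}$ as multisets, and put
\[
 P=(m_1z+n_1)(m_2z+n_2),\qquad \tilde P=(m_3z+n_3)(m_4z+n_4).
\]
Primitivity gives $\tilde P\ne\pm P$. The term is $\prod|v_j|^{-1}$ times the mean of $e^{-it\phi(z)}$ against an amplitude with bounded derivatives, where $\phi=2\log|P/\tilde P|$. It is negligible unless $P$ and $\tilde P$ have coefficient vectors of comparable size $H=|v_1||v_2|\le T^{1-\eta}$.

Let $\delta$ be the sine of the angle between these vectors, so that $\tilde P=\mu P+O(\delta H)$ for a real $\mu$. Since $|P(z)|\asymp H$, we have, at every $z$ near the support,
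\begin{equation}\label{eq:close}
 1\le\rho:=\min\|\tilde P\pm P\|\ll(\delta+|\phi(z)|)H .
\end{equation}
If $\delta\le T^{-1+\eta/2}$, this forces $|\phi|\gg T^{-1+\eta}$, and the $t$-integral is negligible.

Now let $\delta>T^{-1+\eta/2}$. We have $\partial_z\phi=(P'\tilde P-P\tilde P')/(P\tilde P)$, whose numerator is a real polynomial of degree at most two and size $\asymp\delta H^2$. Thus $\phi/\delta$ has at most one critical point $z_0$ near the support, and that point is uniformly non-degenerate. If there is none, the mean is negligible. Otherwise stationary phase, followed by integration in $t$, bounds it by
\[
 O_B\bigl((T\delta)^{-1}(1+T|\phi(z_0)|)^{-B}+T^{-B}\bigr).
\]

Put $r=P(z_0)/\tilde P(z_0)$. Then $P-r\tilde P$ has a double root at $z_0$. As $P$ and $\tilde P$ are not proportional, $r$ is a non-real root of the non-zero real polynomial $\operatorname{disc}(P-X\tilde P)$. Hence
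\[
 |r|^2=\frac{\operatorname{disc}P}{\operatorname{disc}\tilde P}=\frac{k^2}{\tilde k^2},
\]
where $k=|\det(v_1,v_2)|$ and $\tilde k=|\det(v_3,v_4)|$ are positive integers at most $T^{1-\eta}$. The term is therefore negligible unless $k=\tilde k$. In that case $\phi(z_0)=0$, and by \eqref{eq:close} the term is $O(1/(TH\rho))$.

Given $P$, there are at most $\rho T^{o(1)}$ polynomials $\tilde P$ of the same discriminant within distance $\rho$ of $\pm P$: fix the middle coefficient and use the divisor bound, or count directly if an outer coefficient vanishes. The off-diagonal is therefore at most
\[
 T^{-1+o(1)}\Bigl(\sum_{|v|^2\le T^{1-\eta}}|v|^{-1}\Bigr)^2\le T^{-\eta+o(1)}.\qedhere
\]
\end{proof}

\section{Fourth moments of waves}\label{sec:waves}

A \emph{system} is a standard probability space $(X,\mu)$ with an ergodic action of $\R^2$. A \emph{wave} is an element of $L^2(X)$ whose spectral measure is atomless and lies on the unit circle. Unlabelled norms of waves are $L^2$ norms.

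We use the ergodic theorem for an ergodic $\R^d$-action in the following form. For $F\in L^1$ and almost every $x$,
\begin{equation}\label{eq:ergodic}
 \int\psi(y)F(Ly\cdot x)\,dy\longrightarrow\E F\int\psi\qquad(L\to\infty)
\end{equation}
for all continuous, rapidly decreasing $\psi$.

\begin{lemma}\label{lem:wick}
Every real wave satisfies $\E f^4=3\|f\|^4$. By polarisation, all mixed fourth moments of waves are those of a Gaussian family.
\end{lemma}

\begin{proof}
Let $w,w'$ have spectra in short closed arcs $I,I'$ with $I\cap\pm I'=\emptyset$. Then $I-I$ and $I'-I'$ lie in closed cones meeting only at $0$. Take a real band-limited Schwartz function $\psi$. The Fourier supports of $\psi(y)|w(Ly\cdot x)|^2$ and $\psi(y)|w'(Ly\cdot x)|^2$ meet only inside a fixed ball, and there the transforms converge by \eqref{eq:ergodic}. Plancherel's theorem, and the ergodic theorem for the non-negative function $|ww'|^2$, give
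\begin{equation}\label{eq:bilinear}
 \|ww'\|=\|w\|\,\|w'\|.
\end{equation}

Next let $w$ have spectrum in a quarter circle, and split it as $\sum w_j$ over $2^n$ equal arcs. A non-zero chord of this quarter circle determines its endpoints, so the products $w_j\overline{w_k}$ with $|j-k|\ge2$ are orthogonal. (Common endpoints of arcs are removed by shrinking the arcs and using \eqref{eq:bilinear}.) Their sum converges in $L^2$ as $n\to\infty$, with norm at most $\|w\|^2$. The rest of $|w|^2$ then converges in $L^1$. Its spectrum shrinks to the origin, so its limit is constant. Hence $\|w\|_4\ll\|w\|$, and this bound extends to all waves.

Finally split a real $f$ over $2^n$ equal arcs of the whole circle. A non-zero sum of two unit vectors determines them up to order. Call $(j,k)$ close if the $k$th arc equals or adjoins the $j$th arc or its antipode. By \eqref{eq:bilinear}, the sum of $f_jf_k$ over all other pairs has mean zero and squared norm tending to $2\|f\|^4$. The spectra of the close products have bounded overlap away from $0$, so their sum has variance $\ll\sum\|f_j\|^4\to0$. Thus $f^2$ has variance $2\|f\|^4$.
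\end{proof}

\section{An extremal wave and its symmetries}\label{sec:extremal}

From here to the end of Section~\ref{sec:rigid} we assume that Theorem~\ref{thm:rigid} is false. Taking a linear combination of translates, we obtain a real wave of bounded spectral density which is not normally distributed.

\begin{proposition}\label{prop:extremal}
There is a system $X$, generated by the translates of a finite tuple $\bff$ of real waves, with the following properties.
\begin{enumerate}
\item[(i)] The first entry $f$ of $\bff$ is non-zero and has bounded spectral density.
\item[(ii)] The group $C$ of automorphisms of $X$ that commute with $\R^2$ is a Lie group in the weak topology.
\item[(iii)] For some $\varepsilon_0>0$, every ergodic self-joining with $\|\bff(x)-\bff(x')\|\le\varepsilon_0$ is the graph $x=cx'$ of an element $c\in C$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A maximiser.} Consider real waves, in all systems, with spectral density at most $M_0$. For suitable $M_0$, $\theta$ and $\gamma>0$, the functional
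\[
 F(f)=e^{\|f\|^2/2}\,\E\cos(f+\theta)-\cos\theta-\gamma\|f\|^2
\]
has a positive supremum on this class. The fields $a\mapsto f(a\cdot x)$ of a maximising sequence are tight in $C^\infty(\R^2)$, so we may pass to a limit in law. By Lemma~\ref{lem:wick} the covariances converge. The same lemma shows that the variance of the average of $f(a\cdot x)f((a+b)\cdot x)$ over $|a|\le R$ tends to zero as $R\to\infty$, uniformly in the class. Fatou's lemma carries this to the limit. Almost every ergodic component of the limit therefore has the limiting covariance, and one of them gives a maximiser $f\ne0$.

\emph{The second variation.} On the real waves of any system containing $f$, define a symmetric operator by
\[
 \langle T_f\delta,\delta\rangle=-e^{\|f\|^2/2}\,\E\bigl[\cos(f+\theta)(\delta^2-\|\delta\|^2)\bigr].
\]
By Lemma~\ref{lem:wick} and Bessel's inequality, $T_f$ has bounded Hilbert--Schmidt norm and is Lipschitz in $f$. This norm can only increase in an extension. Take an inverse limit of ergodic extensions that come closer and closer to maximising it. We obtain a system $\widehat X$ such that, in every further ergodic extension, $T_f$ vanishes on the orthogonal complement of the waves of $\widehat X$.

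Choose $\gamma_1\in(0,\gamma)$ which is not an eigenvalue. Let $E=E(f)$ be the span of the eigenvectors with eigenvalue above $\gamma_1$. It has a finite orthonormal basis $(e_i)$, and we write $\Pi$ for the projection onto it.

Let $f',f''$ be copies of $f$ in an ergodic extension of $\widehat X$, both within $\varepsilon_0$ of $f$, and put $\delta=f'-f''$. The segment between them lies in the class, and $F$ is maximal at both ends. Its second derivative is therefore non-negative somewhere on the segment. Since $\|f'\|=\|f''\|$, this gives
\[
 2\gamma\|\delta\|^2\le\langle T_f\delta,\delta\rangle+O(\varepsilon_0\|\delta\|^2).
\]
For small $\varepsilon_0$ we conclude that
\begin{equation}\label{eq:finite}
 \|f'-f''\|\ll\|\Pi(f'-f'')\|.
\end{equation}

\emph{Joinings.} Let $X$ be the factor generated by $\bff=(f,e_1,e_2,\dots)$. Given a joining as in (iii), join two copies of it independently over the first coordinate, lift to three copies of $\widehat X$, and take a typical ergodic component. There $\bff'$ and $\bff''$ have the same inner products with $\bff$. By \eqref{eq:finite}, $f'=f''$, and hence $E(f')=E(f'')$. Now $e_i'-e_i''$ lies in $E(f')$ and is orthogonal to the nearby space $E$, so it vanishes. The joining is therefore a graph. By symmetry it is the graph of an automorphism.

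\emph{The group.} The sets $\{c:\|\bff\circ c-\bff\|\le\varepsilon\}$ form a neighbourhood basis of the identity. Take a sequence $c_n$ in the set with $\varepsilon=\varepsilon_0$, and a subsequence along which $\Pi(\bff\circ c_n)$ converges. Then $f\circ c_n$ converges by \eqref{eq:finite}. So do the spaces $E(f\circ c_n)$, and with them the vectors $e_i\circ c_n$. By (iii) the limit comes from an element of $C$. Thus $C$ is locally compact.

Since $E$ is finite-dimensional, \eqref{eq:finite} also gives
\[
 \|\Pi(f\circ c^2-f)\|=(2+o(1))\|\Pi(f\circ c-f)\|\qquad(c\to1).
\]
A small subgroup of $C$ must therefore fix $f$. It then acts on $E$ as a small group of orthogonal matrices, so it is trivial. A locally compact group without small subgroups is a Lie group, by the Gleason--Yamabe theorem \cite{MZ}.
\end{proof}

\section{Enlarging the group of translations}\label{sec:algebra}

Put $\pi(c)w=w\circ c$, and give $C$ the group law that makes $\pi$ a representation. Let $\fc$ be its Lie algebra, and let $W$ be the closed complex span of the images of $\bff$ under the identity component. Every element of $W$ is a wave, and $\fc$ acts faithfully on $W$. In products, we identify $a\in\fc$ with the symmetric operator $-i\,d\pi(a)$ on smooth vectors.

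The translations have central generators $p,q$ with $p^2+q^2=1$. Their spectrum is atomless, so non-zero polynomial functions on the circle act injectively. We may therefore extend scalars to the field $K$ of real rational functions on the circle. Put $u=q/p\in K$.

Let $A\subseteq\fc$ be an abelian subalgebra containing $p$ and $q$, with centraliser $\fh$. By the spectral theorem, $a\in A$ acts as multiplication by $\xi(a)$, where $\xi\in A^*$. ``Almost everywhere'' refers to the spectral type of $W$, and rational functions of $\xi$ are always assumed to have denominators that are non-zero almost everywhere.

For a linear map $B:A\to\fh$ and a real polynomial $P$ on $A^*$, put
\[
 D_BP=\sum_k\partial_kP(\xi)\,B(a_k),
\]
where $(a_k)$ is a basis of $A$. Call $B$ \emph{tangent} if, for every $P$, the operator $D_BP$ kills the $\fh$-smooth vectors of $\ker P(\xi)$. In short, relations among elements of $A$ may be differentiated along $B$. A bilinear map $A\times A\to\fh$ is \emph{bitangent} if it is tangent in each variable.

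\begin{lemma}\label{lem:rotation}
Let $B$ be tangent with values in $A$. If $P(\xi)w=0$, then $P(e^{tB^*}\xi)w=0$ for all real $t$. Moreover
\[
 Bp+iBq=iy(p+iq),
\]
where $y$ takes only finitely many values almost everywhere.
\end{lemma}

\begin{proof}
Here $D_BP$ is again a polynomial, so all its iterates kill $w$. The first assertion follows by analyticity in $t$. In particular, for almost every $\xi$, the exponential polynomial $t\mapsto(p+iq)(e^{tB^*}\xi)$ has modulus one on $\R$. It then has no complex zeros, so it is a constant multiple of $e^{iyt}$, where $iy$ is an eigenvalue of $B$.
\end{proof}

Say that a polynomial $a(s)\in\fc[s]$ has \emph{order} at least $\nu$ if, as an operator, it is divisible by $(s-u)^\nu$.

\begin{lemma}\label{lem:order}
A non-zero polynomial has order less than $\dim\fc$. Suppose that $b\in\fc[s,s']$ is non-zero and divisible by $(s-u)^\nu$ and by $(s'-u)^{\nu'}$. Then some non-zero polynomial of order at least $\nu+\nu'$ has its coefficients in the span of those of $b$.
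\end{lemma}

\begin{proof}
Write $a(s)=\sum_{i\le n}P_i(s)c_i$ with $n\le\dim\fc$ and linearly independent $P_i\in\R[s]$. Their Wronskian at $u$ is a non-zero element of $K$, so order $n$ would force all $c_i$ to vanish. For the second assertion, remove the highest power of $s-s'$ from $b$ and set $s'=s$.
\end{proof}

Call $A$ \emph{admissible} if there is a flag $\R p+\R q=A_0\subseteq\dots\subseteq A_m=A$ in which $A_{j+1}$ is spanned by $A_j$ and the coefficients of a polynomial $b_j(s)$, and
\begin{equation}\label{eq:flag}
 b_j(u)\text{ is a rational function of }\xi|_{A_j}.
\end{equation}

\begin{proposition}\label{prop:A}
There is an admissible $A$ on which every bitangent map is zero and every tangent map takes values in $A$.
\end{proposition}

\begin{proof}
Let $B$ be tangent. Differentiating $p^2+q^2=1$ gives $Bp=-uBq$, so that $D_Bu=p^{-3}Bq$. Let $a\in A[s]$ have order at least $\nu\ge1$, and put $Z_a=-p^{-3}a^{(\nu)}(u)$. Differentiating the relations $a^{(j)}(u)=0$, for $j<\nu$, shows that $Ba$ has order at least $\nu-1$. We also obtain
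\begin{equation}\label{eq:derive}
 B(p+sq)=(s-u)Bq,\qquad (Ba)^{(\nu-1)}(u)=Z_a\,Bq .
\end{equation}

\emph{Construction.} Start with $J_0=\fc$. If the largest order $\nu_i$ of a non-zero polynomial in $J_i[s]$ is at least $3$, let $\fa_i$ be the span of the coefficients of all $a\in J_i[s]$ of that order, and put
\[
 J_{i+1}=\{c\in J_i:\ cZ_a=0\text{ for all these }a\}.
\]
This is a subalgebra, and it is proper because $Z_a^2\ne0$. We eventually reach a subalgebra $J$ in which all orders are at most $2$. Let $\fa$ be the span of the coefficients of its polynomials of order $2$.

Lemma~\ref{lem:order}, applied to $[a(s),a'(s')]$, shows that $A'=A_0+\sum\fa_i+\fa$ is abelian. Let $A$ consist of the elements of $\fc$ that are rational functions of $\xi|_{A'}$. It is abelian and admissible, and a tangent map on $A$ is determined by its restriction to $A'$ through the chain rule. Let $\beta$ be bitangent on $A$, and put $Y=\beta(q,q)$. We shall show that $\beta=0$.

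\emph{Orders at least three.} Suppose inductively that $\beta$ takes values in $J_i$ and kills $\fa_j$, in either variable, for $j<i$. Let $a\in J_i[s]$ have order $\nu=\nu_i$. Since $2\nu-2>\nu$, Lemma~\ref{lem:order} gives $\beta(a(s),a(s'))=0$. By \eqref{eq:derive}, $Z_a^2Y=0$, and so $Z_aY=0$.

Hence $\beta(p+s'q,a(s))$ is divisible by $(s'-u)(s-u)^\nu$, and must vanish. The same holds with the variables exchanged. If $a'\in J_i[s]$ is any polynomial used in the construction, then $\beta(a(s),a'(s'))$ is now divisible by $(s-u)^{\nu-1}(s'-u)^2$, so it vanishes too. Thus $\beta$ kills $\fa_i$ in the first variable, and likewise in the second.

Now take $B=\beta(b,\cdot)$ with $b\in A$. Since $Ba=0$, we have $(Bq)Z_a=(Bp)Z_a=0$. If $c$ lies in $\fa$ or in a later $\fa_j$, then $cZ_a=0$, and tangency for the linear polynomial $c$ gives $(Bc)Z_a=0$. So $B$ takes values in $J_{i+1}$. By induction, $\beta$ takes values in $J$ and kills every $\fa_i$.

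\emph{Order two.} Let $\mathcal Z$ be the $K$-span of the operators $a''(u)$, for $a\in J[s]$ of order $2$. It is finite-dimensional. The identity $\beta(p+sq,p+sq)=(s-u)^2Y$ shows that $Y\in\fa\cap\mathcal Z$. For $a$ of order $2$, the polynomial $\beta(p+sq,a(s))$ has order at least $2$, and its second derivative at $u$ is $2Z_aY$. Hence $Y\mathcal Z\subseteq\mathcal Z$, and $Y$ is algebraic over $K$.

Let $\fb$ be the space of elements of $A$ that are algebraic over $K$. The minimal polynomial of $b\in\fb$ is squarefree, since $b$ is a multiplication operator. Differentiating it gives $Bb=b_qBq$ for every tangent $B$, with $b_q\in K[b]$. Therefore $\beta(b,b')=b_qb'_qY\in\fb$ for $b,b'\in\fb$. Apply Lemma~\ref{lem:rotation} on $\fb$ to $\beta(q,\cdot)$ and $\beta(p,\cdot)$. It shows that $Y/p$ and $uY/p$ both take finitely many values. As $u$ has atomless distribution, $Y=0$.

For $a,a'\in J[s]$ of order $2$, the polynomial $\beta(p+s'q,a(s))$ is now divisible by $(s'-u)(s-u)^2$. It vanishes, as does its counterpart with the variables exchanged. Then $\beta(a(s),a'(s'))$ is divisible by $(s-u)^2(s'-u)^2$, and vanishes as well. Thus $\beta=0$.

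\emph{Closure.} Finally choose $A$ of largest dimension among the admissible algebras with no non-zero bitangent map. Let $B$ be tangent. The map $[B\cdot,B\cdot]$ is bitangent, so $A^+=A+BA$ is abelian. It is admissible: adjoin $B(p+sq)$ and then the $Bb_j(s)$ in turn, and differentiate \eqref{eq:flag}.

If $B'$ is tangent on $A^+$ and kills $A$, then $B'B$ is tangent on $A$, because $D_{B'}(D_BP)=D_{B'B}P$. A bitangent map on $A^+$ therefore vanishes successively on $A\times A$, on $A\times BA$ and $BA\times A$, and on $BA\times BA$. By maximality, $A^+=A$.
\end{proof}

\section{The continuation estimate}\label{sec:continue}

Fix this $A$, with a Euclidean norm, and put $d=\dim A$. It acts on $X$ through the exponential map. We take $X$ to be a compact metric model on which the identity component of $C$ acts continuously.

Let $\fs$ be the space of tangent maps, and let $\mathcal S\subseteq GL(A)$ be the group generated by $\exp\fs$. Write $w_{x,g}(a)=w(ga\cdot x)$. By Lemma~\ref{lem:rotation},
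\begin{equation}\label{eq:pde}
 P(\xi)w=0\quad\Longrightarrow\quad P(-i\nabla)w_{x,g}=0\qquad(g\in\mathcal S).
\end{equation}

Let the polynomials $P_j$ be $p^2+q^2-1$ and the relations \eqref{eq:flag} with denominators cleared. For non-zero $k\in A^*$, the first member of the flag on which $k$ is non-zero supplies a $j$ such that $k\cdot\nabla P_j\ne0$ almost everywhere. By compactness, the spectral measure $\sigma$ of any finite tuple in $W$ satisfies
\begin{equation}\label{eq:nondeg}
 \sup_{|k|=1}\sigma\{\xi:\max_j|k\cdot\nabla P_j(\xi)|\le\delta\}\longrightarrow0\qquad(\delta\to0).
\end{equation}

By a \emph{smoothing} of $w$ we mean $\int\phi(c)\pi(c)w\,dc$, where $\phi$ is smooth and compactly supported in the identity component. Take a basis of $\fs$. The functions $y$ of Lemma~\ref{lem:rotation} are polynomials with finitely many values, so the indicators of their joint level sets agree almost everywhere with polynomials. Hence some non-zero smoothing $w_*$ of $f$ has its spectrum in one level set. Its planar spectral density is bounded. By Lemma~\ref{lem:rotation}, each $g\in\mathcal S$ multiplies $p+iq$ by a constant on that spectrum. There is therefore a rotation $R_g$ such that
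\begin{equation}\label{eq:star}
 w_*(gb\cdot x)=w_*(R_gb\cdot x)\qquad(b\in A_0).
\end{equation}

Choose a finite tuple $\bw$ of real smoothings of entries of $\bff$, containing $\Real w_*$ and $\Imag w_*$, such that $c\mapsto d\pi(c)\bw$ is injective on $\fc$. Then adjoin smoothings that approximate $\bff$ very closely. For a self-joining $\lambda$, put
\[
 V=\bw(x)-\bw(x'),\qquad D(\lambda)=\|V\|_{L^2(\lambda)}.
\]
By Proposition~\ref{prop:extremal} there is $\varepsilon_1>0$ such that every $\R^2$-ergodic self-joining with $D\le\varepsilon_1$ is a graph $x=e^\kappa x'$, with $\kappa\in\fc$ and $|\kappa|\asymp D$.

We shall use the following averaging inequality twice. In a unitary representation of $A$, let $F_i$ have spectrum in $\Xi_i$, and let $\sigma_i>0$. Then
\begin{equation}\label{eq:averaging}
 \Bigl\|\mathbf 1_\Xi\sum_iF_i\Bigr\|^2\le
 \sup_{k\in\Xi}\Bigl(\sum_i\sigma_i\mathbf 1_{\Xi_i}(k)\Bigr)\sum_i\frac{\|F_i\|^2}{\sigma_i}.
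\end{equation}
To see this, pair with a unit vector whose spectrum lies in $\Xi$ and apply Cauchy--Schwarz.

\begin{lemma}\label{lem:joining}
An $A$-ergodic self-joining with $D\le\varepsilon_1$ is a graph $x=e^\kappa x'$, with $\kappa\in\fh$ and $|\kappa|\asymp D$.
\end{lemma}

\begin{proof}
For $w,w'\in W$, let $\Gamma(w,w')$ be the conditional expectation of $w(x)\overline{w'(x')}$ on the $A_0$-invariant sets. Then $|\Gamma|\le\|w\|\|w'\|$. We claim that these functions are $A$-invariant.

Suppose that they are all $A_j$-invariant. Then $\Gamma(mw,w')=\Gamma(w,\overline mw')$ for bounded functions $m$ of $\xi|_{A_j}$. By density we may assume that $\xi$ and $u$ are bounded on the spectra of $w$ and $w'$. Split the range of $u$ into intervals $I$ of length $\delta$, choose $s_I\in I$, and put $\sigma_I=\|w_I\|^2+\|w_I'\|^2$. Then $\Gamma=\sum_I\Gamma(w_I,w_I')$.

By \eqref{eq:flag}, translation by $tb_j(s_I)$ changes the $I$th term by $O(|t|\delta\sigma_I)$. After convolution in $t$, that term is within $O(t_0\delta\sigma_I)$ of a function that is bounded by $\sigma_I$ and has spectrum in $\{k:|k(b_j(s_I))|\le1/t_0\}$.

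Apply \eqref{eq:averaging} to the set of $k$ for which the polynomial $k(b_j(s))$ has a coefficient exceeding a fixed positive number in modulus. Since $u$ is atomless, the supremum tends to zero as $\delta\to0$ and then $t_0\to\infty$. Hence $\Gamma$ is $A_{j+1}$-invariant, and the claim follows.

The $\R^2$-ergodic components of the joining thus have the same cross-covariances, so they are all the graph of a single $e^\kappa$. Invariance under $A$ gives $\kappa\in\fh$.
\end{proof}

By finite-dimensionality, $\fs$ is cut out of $\operatorname{Hom}(A,\fh)$ by finitely many equations
\begin{equation}\label{eq:tests}
 \langle(D_BP)w,\tilde w\rangle=0,\qquad w,\tilde w\in\ker P(\xi)\text{ being $\fh$-smooth}.
\end{equation}
By Egorov's theorem, choose $X_0$ with $\mu(X_0)>2/3$ on which the ergodic averages \eqref{eq:ergodic} for $A$ converge uniformly for each function in a countable family. The family consists of a dense sequence of continuous functions $\phi$, together with the functions $|w-\phi|^4$, where $w$ is any $\fh$-derivative (of any order) of an entry of $\bw$ or of a vector in \eqref{eq:tests}. We also require uniform convergence for the planar averages of $|w_*|^2$. Let $\|\cdot\|_L$ denote the root mean square over the ball $\mathcal B_L\subset A$ of radius $L$.

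\begin{proposition}\label{prop:continue}
There is a constant $K_0$ with the following property. For every $M\ge2$ and every sufficiently small $\varepsilon>0$ there is $L_0$ such that, whenever $L\ge L_0$, $x,x'\in X_0$, the maps $g,g'\in\mathcal S$ are within $1/L_0$ of the identity, and
\[
 \|\bw_{x,g}-\bw_{x',g'}\|_L\le\varepsilon,
\]
there are $B\in\fs$ and $c\in\fh$ with $|B|,|c|<K_0\varepsilon$ and
\[
 \bigl\|\bw_{x,\,g\exp(B/L)}-(\bw+d\pi(c)\bw)_{x',g'}\bigr\|_{ML}<\varepsilon/4 .
\]
\end{proposition}

\begin{proof}
Fix $M$. Suppose that, for arbitrarily small $\varepsilon$, there is a sequence of counterexamples with $L_n\to\infty$ and $g_n,g_n'\to1$. Push $L_n^{-d}\,da$ forward by
\[
 a\mapsto(a/L_n,\ g_na\cdot x_n,\ g_n'a\cdot x_n').
\]
A subsequence converges to a measure $dy\,d\lambda_y$, where each $\lambda_y$ is an $A$-invariant self-joining. By the choice of $X_0$ and H\"older's inequality, we may pass to the limit in products of up to four of the listed vectors, or of their convolutions with Schwartz functions. Put $D(y)=D(\lambda_y)$, so that $\|D\|_1\le\varepsilon$ in the notation above.

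\emph{Transport.} Let $w,\tilde w\in\ker P(\xi)$. Use \eqref{eq:pde} and integrate by parts against $\psi(a/L_n)$. The terms of order $1/L_n$ give
\begin{equation}\label{eq:transport}
 \operatorname{div}_y\bigl\langle(\nabla P(\xi)w)(x),\tilde w(x')\bigr\rangle_{\lambda_y}=0 .
\end{equation}
The same computation applies to the pair $m(\xi)V,V$, with $m$ smooth and compactly supported and $P=P_j$.

Let $(c_l)$ be a basis of $\fh$, and let $\sigma$ be the spectral measure of the tuple $(\bw,d\pi(c_l)\bw)$. In an $A$-ergodic joining the spectral measure of $V$ is $O(D^2\sigma)$. This is clear if $D>\varepsilon_1$. Otherwise it follows from Lemma~\ref{lem:joining}, since $\kappa$ commutes with $A$. Thus under $\lambda_y$ the spectral measure of $V$ is $e(y,\xi)\,d\sigma$, where
\[
 e(y,\xi)\ll D(y)^2,\qquad \nabla P_j(\xi)\cdot\nabla_ye(y,\xi)=0 .
\]

\emph{Growth.} Let $1\le|y|\le1+\delta$. Consider the $\xi$ for which none of the lines $y+\R\nabla P_j(\xi)$ meets $\mathcal B_1$ in a chord of length at least $\delta$. By \eqref{eq:nondeg}, if $\delta$ is a small constant, these $\xi$ contribute at most half of $D(y)^2=\int e\,d\sigma$. Following the other $\xi$ along their lines gives $\int_{\mathcal B_{1+\delta}}D^2\ll\int_{\mathcal B_1}D^2$. This holds at every scale. Hence, for some constant $N$,
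\begin{equation}\label{eq:growth}
 \int_{\mathcal B_R}D(y)^2\,dy\ll R^N\varepsilon^2\qquad(R\ge1).
\end{equation}

\emph{Compactness.} Let $V'$ be $V$ or one of the $(d\pi(c_l)\bw)(x')$. For an ergodic component $\lambda$ of $\lambda_y$, collect the numbers $\langle V,V'\rangle_\lambda$ into a vector $\Delta(\lambda)$. Then $|\Delta|\asymp D(\lambda)$. On the graphs of Lemma~\ref{lem:joining}, $\Delta$ equals an injective linear function of $\kappa$ plus $O(|\kappa|^2)$.

Fix a positive band-limited Schwartz function $\psi$. Choose finitely many real smooth $m_i$, with supports of diameter $\delta$, such that $\sum m_i^2\le1$ with equality on $|\xi|\le\Lambda$. Put $\sigma_i=\int m_i^2\,d\sigma$, discarding indices for which this is zero. Let $V_n,V_n'$ be the functions on $A$ corresponding to $V,V'$. Let $F_i$ be the average, over balls of radius $r$, of
\[
 \psi(a/L_n)\;m_i(-i\nabla)V_n\cdot\overline{m_i(-i\nabla)V_n'} .
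\]

The Fourier transforms of $V_n$ and $V_n'$ are supported where all the $P_j$ vanish. So if $k$ is a frequency of $F_i$ with $|k|\ge1/(\delta L_n)$, then $|k\cdot\nabla P_j|\ll_\Lambda\delta|k|$ on the support of $m_i$, for every $j$. Let $n\to\infty$ and then $r\to\infty$. The mean ergodic theorem gives
\[
 L_n^{-d}\|F_i\|_{L^2(A)}^2\longrightarrow
 \int\psi^2|\langle m_iV,m_iV'\rangle_\lambda|^2
 \le4\sigma_i\int\psi^2\|m_iV\|_\lambda^2 ,
\]
where the integrals are over $y$ and the components $\lambda$ of $\lambda_y$.

Now apply \eqref{eq:averaging} to the frequencies $|k|\ge1/(\delta L_n)$, and use \eqref{eq:nondeg} and \eqref{eq:growth}. The region $|\xi|>\Lambda$ costs $O(\varepsilon\,\sigma\{|\xi|>\Lambda\}^{1/2})$. We find that $\psi\Delta/\varepsilon$ is within $o(1)$ in $L^2$ of a function of $y$ whose frequencies are at most $1/\delta$. Here $o(1)\to0$ as $\delta\to0$, uniformly in $\varepsilon$.

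It follows that $\Delta$ depends on $y$ alone, and that the functions $\Delta/\varepsilon$ are precompact in $L^2_{\mathrm{loc}}$. In particular $D(\lambda)^2/\varepsilon^2$ is locally uniformly integrable. The components with $D(\lambda)>\sqrt\varepsilon$ therefore contribute $o(\varepsilon^2)$ to $\int D^2$ on bounded sets. On the other components, along a subsequence $\varepsilon\to0$, the quotient $\kappa/\varepsilon$ converges in $L^2_{\mathrm{loc}}$ to a function $\kappa_0:A\to\fh$ with $\|\kappa_0\|_1\ll1$.

\emph{Linearisation.} The components with $D>\varepsilon_1$ have mass $O(\varepsilon^2)$ on bounded sets. We may therefore take the first-order term of \eqref{eq:transport} for each equation in \eqref{eq:tests}. It says that the distributional derivative of $\kappa_0$ takes values in $\fs$. The second derivative is then bitangent, so it vanishes by Proposition~\ref{prop:A}. Thus $\kappa_0(y)=c_0+B_0y$, with $B_0\in\fs$ and $|c_0|,|B_0|<K_0$, where $K_0$ does not depend on $M$.

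Take $B=-\varepsilon B_0$ and $c=\varepsilon c_0$. As $n\to\infty$, the square of the norm to be estimated tends to the average over $y\in\mathcal B_M$ of
\[
 \bigl\|\bw(By\cdot x)-(\bw+d\pi(c)\bw)(x')\bigr\|_{\lambda_y}^2 .
\]
By the preceding paragraphs this average is $o(\varepsilon^2)$, a contradiction.
\end{proof}

\section{The rigidity theorem}\label{sec:rigid}

Let $\mathcal R_L$ be the set of pairs $(x,x')$ such that, for some rotation $R$, the average of $w_*(Rb\cdot x)\overline{w_*(b\cdot x')}$ over the planar disc $|b|\le L/4$ has modulus at least $\|w_*\|^2/2$.

\begin{lemma}\label{lem:rare}
We have $(\mu\times\mu)(\mathcal R_L)\ll1/L$.
\end{lemma}

\begin{proof}
Call the average $S(\theta)$, where $\theta$ is the angle of $R$. Since $w_*$ has bounded spectral density, $\E|S|^2\ll1/L$ and $\E|S'|^2\ll L$. Lemma~\ref{lem:wick} in each variable, together with Minkowski's inequality, bounds the $L^4$ norms of $S$ and $S'$ by a constant times their $L^2$ norms. Therefore
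\[
 \E\sup_\theta|S|^4\ll\int_0^{2\pi}\E\bigl(|S|^4+|S|^3|S'|\bigr)\,d\theta\ll1/L.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We first note that there is $\varepsilon_2>0$ such that, for $x\in X_0$ and distinct $g,\tilde g$ sufficiently close to the identity,
\begin{equation}\label{eq:unique}
 \|\bw_{x,g}-\bw_{x,\tilde g}\|_r^2\ge\varepsilon_2\qquad\text{at }r=1/\|g-\tilde g\|.
\end{equation}
Indeed, every limit of the left side, as $g,\tilde g\to1$, is the average over $y\in\mathcal B_1$ of $\|\pi(By)\bw-\bw\|^2$, for some linear map $B$ of norm one. These averages have a positive minimum.

Choose $X_1\subseteq X_0$ of positive measure on which the ergodic averages of $\mathbf 1_{X_0}$ also converge uniformly. Take $M$ large, then $\varepsilon$ small, then $L_0$ large, and put $L_j=M^jL_0$. We construct sets $\mathcal Q_j\subseteq X_1$, and elements $g_x\in\mathcal S$ depending on $j$, such that
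\[
 \|\bw_{x,g_x}-\bw_{x',g_{x'}}\|_{L_j}\le\varepsilon\qquad(x,x'\in\mathcal Q_j).
\]
Separability gives $\mathcal Q_0$ of positive measure, with $g_x=1$.

Given $\mathcal Q_j$, fix $x'$ in it and apply Proposition~\ref{prop:continue} to each $x\in\mathcal Q_j$. Choose $B_x$ and $c_x$ measurably from countable dense sets, and replace $g_x$ by $g_x\exp(B_x/L_j)$. The accumulated change is $O(\varepsilon/L_0)$, so the proposition remains applicable. Cover the ball $|c|\le K_0\varepsilon$ by $K_1$ sets whose diameter is a small constant times $\varepsilon$, and let $\mathcal Q_{j+1}$ be the largest of the corresponding parts of $\mathcal Q_j$. The triangle inequality gives the required property. The number $K_1$ is independent of $M$ and $\varepsilon$, so we may take $M\ge K_1^4$. Then
\begin{equation}\label{eq:many}
 \mu(\mathcal Q_j)\gg L_j^{-1/4}.
\end{equation}

It remains to pass from balls in $A$ to discs in the plane. Write $L=L_j$, with $j$ large. For $x,x'\in\mathcal Q_j$ put $g=g_xg_{x'}^{-1}$. For $|\tau|\le\varepsilon$, the function
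\[
 a\mapsto|\bw((\tau+ga)\cdot x)-\bw(a\cdot x')|^2
\]
has average $O(\varepsilon^2)$ on $\mathcal B_{L/2}$. By the Hardy--Littlewood maximal inequality, Markov's inequality and the choice of $X_1$, at least half of the points $a\in\mathcal B_{L/4}$ satisfy the following conditions, in which $t=\tau+ga$.
\begin{enumerate}
\item[(a)] The function has average at most $\varepsilon$ on every ball about $a$ of radius at most $L/4$.
\item[(b)] It has average at most $\varepsilon$ on the planar disc about $a$ of radius $L/4$.
\item[(c)] The point $t\cdot x$ lies in $X_0$.
\end{enumerate}
These quadruples $(x,x',a,t)$ have measure $\gg_\varepsilon\mu(\mathcal Q_j)^2L^d$.

Make the measure-preserving substitution $(x_1,x_1')=(t\cdot x,a\cdot x')$. By (b), (c) and \eqref{eq:star}, the new pair lies in $\mathcal R_L$. By (a), (c) and \eqref{eq:unique}, it determines $g$ to within $4/L$, provided that $4\varepsilon<\varepsilon_2$. So, once $x_1$, $x_1'$ and $a$ are given, $t$ lies in a set of bounded diameter. It follows that
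\[
 \mu(\mathcal Q_j)^2\ll_\varepsilon(\mu\times\mu)(\mathcal R_L)\ll1/L .
\]
This contradicts \eqref{eq:many}.
\end{proof}

\section{Hardy's function and its zeros}\label{sec:zeros}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
By approximation in total variation, we may use the smooth densities of Section~\ref{sec:mean}. Put
\[
 \Theta=\chi(\tfrac12+it)^{-1/2}\frac{\zeta(1+2it)}{|\zeta(1+2it)|}.
\]
Fix $\eta$ and finitely many real $\tau_j$. The variable $\Theta$ and the fields $U_T(\cdot,\tau_j)$ are jointly tight. Consider any limit in law.

The limit is stationary in $h$, with $\Theta$ invariant. Indeed, replacing $z$ by $z+h'\Imag z/t$ changes the law of $(z,t)$ by $o(1)$ in total variation, and changes $U_T(h,\tau)$ into $U_T(h+h',\tau)+O(T^{-1/2})$.

Since $J_0$ tends to zero at infinity, Proposition~\ref{prop:moments} and Fatou's lemma show that the averages over $|h|\le R$ of
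\[
 U(h+h',\tau_j)\overline{U(h,\tau_k)}-\mathcal K(h',\tau_j-\tau_k)
 \qquad\text{and}\qquad U(h+h',\tau_j)U(h,\tau_k)
\]
tend to zero in mean square as $R\to\infty$. So in almost every ergodic component $U$ has covariance $\mathcal K$ and zero pseudo-covariance, while $\Theta$ is constant. The spectral measure of each field $\Real\sum_jc_jU(\cdot,\tau_j)$ is then a multiple of arc length, and Theorem~\ref{thm:rigid} makes that field Gaussian. Consequently the finite-dimensional distributions of
\begin{equation}\label{eq:model}
 2\Real\bigl(\Theta e^{i\tau}U_T(0,\tau)\bigr)
\end{equation}
converge to those of the centred Gaussian process with covariance $(6/\pi)\int_\eta^1\cos(b\tau)\,db$.

Let $s=\frac12+it+i\tau/\LL$, with $\tau$ bounded and complex. The usual contour shift \cite[Section~5.2]{IK} gives
\[
 \zeta(s,z)=\sum_vQ(v)^{-s}V_s(Q(v))+\chi(s)\sum_vQ(v)^{s-1}V_{1-s}(Q(v))+O(T^{-1}),
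\]
where
\[
 V_s(y)=\frac1{2\pi i}\int_{(2)}(\pi y)^{-w}\frac{\Gamma(s+w)}{\Gamma(s)}e^{w^2}\frac{dw}w .
\]
By Stirling's formula, $t^j\partial_t^jV_s(y)\ll(1+y/T)^{-3}$ and $V_s(y)=1+O((y/T)^{1/4})$. Also $\chi(s)^{-1/2}=\chi(\frac12+it)^{-1/2}e^{i\tau+o(1)}$.

Lemma~\ref{lem:second} now gives $\E|Z(t+\tau/\LL,z)|^2\ll\LL$. Since $\log|\zeta(1+2it)|$ has a limiting distribution, the analytic functions in the theorem are tight.

For real $\tau$, replace $V_s(Q(v))$ by the indicator of the vectors $v=kv_0$ with $k\le1/\eta$, $v_0$ primitive and $|v_0|^2\le T^{1-\eta}$. By Lemma~\ref{lem:second} this costs $O(\eta\LL+1)$ in mean square. The first sum becomes $\LL^{1/2}U_T(0,\tau)\sum_{k\le1/\eta}k^{-2s}$. Its last factor differs from $\zeta(1+2it)$ by a quantity of mean square $O(\eta)+o(1)$. Hence $Z/(|\zeta(1+2it)|\LL^{1/2})$ differs from \eqref{eq:model} by a quantity that tends to zero in probability as $T\to\infty$ and then $\eta\to0$. This identifies the limit as $G$.
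\end{proof}

\subsection{Critical-line proportions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with the zeros of $G$. Put $S=\sinh(2\alpha)/(2\alpha)$. The real and imaginary parts of $G(i\alpha)$ are independent, with variances $\sigma_\pm^2=(S\pm1)/2$. Therefore
\[
 \E\log|G(i\alpha)|=\log(\sigma_++\sigma_-)+\mathrm{const}=\tfrac12\operatorname{arcosh}S+\mathrm{const}.
\]
The intensity of the zeros is $(2\pi)^{-1}$ times the Laplacian of this function. So the strip $|\Imag\tau|<\alpha$ contains on average $\Phi(\alpha)/\pi$ zeros per unit length. We have
\[
 \Phi(0+)=1/\sqrt3,\qquad\Phi(\infty)=1 .
\]
Real zeros are almost surely simple, by Bulinskaya's lemma. The process $G$ has atomless spectral measure and is therefore ergodic, so these mean densities are also its almost sure densities.

Fix $0<\alpha<\alpha'$, and consider three kinds of zero with $0<\Real\tau<H$: the simple real zeros, those with $0<|\Imag\tau|<\alpha$, and those with $\alpha<|\Imag\tau|<\alpha'$. By Hurwitz's theorem, each count is lower semicontinuous on the non-zero entire functions that are real on $\R$. Given $\varepsilon>0$, take $H$ large and then $T$ large. By Theorem~\ref{thm:gauss}, outside a set of $(z,t)$ of probability $\varepsilon^2$, each count for $Z(t+\tau/\LL,z)$ is at least $1-\varepsilon$ times its mean for $G$.

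Now integrate over $t$. Outside a set of $z$ of measure $O(\varepsilon)$, the numbers of zeros of the three kinds with ordinate in $[T,2T]$ are at least $(1-O(\varepsilon))\pi^{-1}T\LL$ times
\[
 \frac1{\sqrt3},\qquad\Phi(\alpha)-\frac1{\sqrt3},\qquad\Phi(\alpha')-\Phi(\alpha),
\]
respectively. These three numbers add up to $\Phi(\alpha')$, which tends to $1$ as $\alpha'\to\infty$. By \eqref{eq:N}, the first two lower bounds are therefore asymptotic equalities in measure, and multiple critical zeros have proportion zero.

Finally, sum over the intervals $[2^{-j-1}T,2^{-j}T]$ with $0\le j<J$, using the continuity of $\Phi$. By \eqref{eq:N}, the remaining zeros have proportion $2^{-J}+o(1)$. Letting $J\to\infty$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} L. Alp\"oge and R. Furman, \emph{More than two thirds of the zeta zeros are simple and on the critical line}, arXiv:2608.13637.
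\bibitem{Be} M. V. Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A 10 (1977).
\bibitem{BBL} E. Bogomolny, O. Bohigas and P. Leboeuf, \emph{Quantum chaotic dynamics and random polynomials}, J. Stat. Phys. 85 (1996).
\bibitem{BH} E. Bombieri and D. A. Hejhal, \emph{On the distribution of zeros of linear combinations of Euler products}, Duke Math. J. 80 (1995).
\bibitem{DK} G. Djankovi\'c and R. Khan, \emph{On the random wave conjecture for Eisenstein series}, Int. Math. Res. Not. (2020).
\bibitem{Du} J. E. A. Dunnage, \emph{The number of real zeros of a random trigonometric polynomial}, Proc. London Math. Soc. 16 (1966).
\bibitem{FMS} D. W. Farmer, F. Mezzadri and N. C. Snaith, \emph{Random polynomials, random matrices, and $L$-functions}, arXiv:math-ph/0509044.
\bibitem{Fe} N. D. Feldheim, \emph{Zeroes of Gaussian analytic functions with translation-invariant distribution}, Israel J. Math. 195 (2013).
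\bibitem{FS} C. Foia\c s and \c S. Str\u atil\u a, \emph{Ensembles de Kronecker dans la th\'eorie ergodique}, C. R. Acad. Sci. Paris 267 (1968).
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988).
\bibitem{HR} D. A. Hejhal and B. N. Rackner, \emph{On the topography of Maass waveforms for $\mathrm{PSL}(2,\mathbb Z)$}, Experiment. Math. 1 (1992).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{Ko} H. Kober, \emph{Nullstellen Epsteinscher Zetafunktionen}, Proc. London Math. Soc. 42 (1936).
\bibitem{La} Y. Lamzouri, \emph{Isolated zeros of the Riemann zeta function and zeros of linear combinations of Dirichlet $L$-functions}, arXiv:2610.26841.
\bibitem{Ma} J. Marklof, \emph{Limit theorems for theta sums}, Duke Math. J. 97 (1999).
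\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological Transformation Groups}, Interscience, 1955.
\bibitem{PC} A. Pearce-Crump, \emph{Optimising Selberg's method for critical zeros}, arXiv preprint, 2026.
\bibitem{PT} H. S. A. Potter and E. C. Titchmarsh, \emph{The zeros of Epstein's zeta-functions}, Proc. London Math. Soc. 39 (1935).
\bibitem{Ra} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).
\bibitem{Re} I. S. Rezvyakova, \emph{The Epstein zeta-function contains a positive proportion of non-trivial zeros on the critical line}, arXiv:2411.18492.
\bibitem{Sel} A. Selberg, \emph{On the zeros of Riemann's zeta-function}, Skr. Norske Vid.-Akad. Oslo I, no. 10 (1942).
\end{thebibliography}

\end{document}
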